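\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\title{Pinned $k$-stars at and near the threshold $\max\{k,n/2\}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

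\begin{document}

\begin{abstract}
For a compact set $E\subset\R^n$ and $1\le k<n$, we ask when there are pins $x_1,\dots,x_k\in E$ such that
\[
\{(|x_1-y|,\dots,|x_k-y|):y\in E\}
\]
has positive Lebesgue measure in $\R^k$. Borges, Ou and Pasquariello obtained a Hausdorff dimension threshold of roughly $\frac{n+k}{2}$, and no threshold below $\max\{k,\frac n2\}$ is possible. For $k>n/2$ we prove the sharp result: $\dim(E)>k$ suffices. For $k\le n/2$ we obtain the threshold
\[
\frac n2+\min\Big\{\frac{n+2k}{4n+2},\ \frac{6k}{n}\log_2\frac nk\Big\}.
\]
When $k=1$, this lowers the threshold in the pinned Falconer distance problem from $\frac n2+\frac14-\frac1{8n+4}$ to $\frac n2+O(\frac{\log n}{n})$. The same thresholds hold for pinned $k$-simplices and for all $k$-admissible pinned graphs.
\end{abstract}

\maketitle

\section{Introduction and main results}

Falconer \cite{F} asked how large the Hausdorff dimension of a compact set $E\subset\R^n$, $n\ge2$, has to be for its set of distances to have positive length, and showed that no threshold below $n/2$ can work. A proof that $\dim(E)>n/2$ suffices was recently released by OpenAI \cite{OAI}; see also \cite{BIY,ILLLR}. The pinned problem asks for more, namely for a point $x\in E$ such that
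\[
\Delta_x(E)=\{|x-y|:y\in E\}
\]
has positive length. To our knowledge it remains open. Guth, Iosevich, Ou and Wang \cite{GIOW} obtained the threshold $5/4$ in the plane, and Du, Ou, Ren and Zhang \cite{DORZ} obtained
\begin{equation}\label{eq:DORZ}
\dim(E)>\frac n2+\frac14-\frac1{8n+4},\qquad n\ge3 .
\end{equation}
See \cite{Liu,GLW} for planar sets with restricted packing dimension, and \cite{CS} for recent progress in $\R^3$ and $\R^4$.

This paper concerns the problem with $k$ pins. For $\bm x=(x_1,\dots,x_k)$ put
\[
d_{\bm x}(y)=(|x_1-y|,\dots,|x_k-y|),\qquad \Delta^{k\text{-star}}_{\bm x}(E)=d_{\bm x}(E)\subset\R^k .
\]
Iosevich, Pham, Pham and Shen \cite{IPPS} showed that this set has positive measure for some $\bm x\in E^k$ when $\dim(E)>\frac{n+k}2$. Borges, Ou and Pasquariello \cite{BOP} lowered the threshold to
\[
\alpha_+(n,k)=\frac{n^2+nk+k}{2n+1}.
\]
Afterwards Pham, Shen and Xue \cite{PSX} reached the threshold $k$ in the case $k=n-1\ge2$, and for Salem sets whenever $2\le k<n$.

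There are two obstructions. Since $d_{\bm x}$ is Lipschitz, every $k$-star set is null if $\mc H^k(E)=0$, which can happen when $\dim(E)=k$. Every $k$-star set is also null in Falconer's examples. The statement one would most like is therefore the following.

\begin{conjecture}\label{conj}
Let $1\le k<n$. If $E\subset\R^n$ is compact and $\dim(E)>\max\{k,n/2\}$, then $\mc L^k(\Delta^{k\text{-star}}_{\bm x}(E))>0$ for some $\bm x\in E^k$.
\end{conjecture}

In its simplest form, our result reads as follows.

\begin{theorem}\label{thm:simple}
Let $1\le k<n$ and let $E\subset\R^n$ be compact. Suppose that
\[
\dim(E)>
\begin{cases}
k&\text{if }k>n/2,\\[1mm]
\dfrac n2+\min\Big\{\dfrac{n+2k}{4n+2},\ \dfrac{6k}{n}\log_2\dfrac nk\Big\}&\text{if }k\le n/2 .
\end{cases}
\]
Then $\mc L^k(\Delta^{k\text{-star}}_{\bm x}(E))>0$ for some $\bm x\in E^k$.
\end{theorem}

\begin{remark}
This proves Conjecture \ref{conj} for all $k>n/2$. We do not prove it for $k\le n/2$, where it would imply the pinned Falconer conjecture. In that range our threshold exceeds the conjectured one by less than $1/2$, and by $o(1)$ when $k=o(n)$. It is smaller than $\alpha_+(n,k)$ for every $k\ge2$. For $k=1$ it improves on \eqref{eq:DORZ} for all $n\ge200$. We have not optimized the constants $6$ and $200$.
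\end{remark}

The full statements concern measures.

\begin{definition}
An \emph{$\alpha$-Frostman measure} is a compactly supported Borel probability measure $\mu$ with $\mu(B(x,r))\lesssim r^\alpha$ for all $x$ and $r$. A measure on $\R^n$ is \emph{nondegenerate} if it vanishes on every affine hyperplane.
\end{definition}

\begin{atheorem}\label{thm:A}
Let $1\le k<n$ and let $\mu$ be a nondegenerate $\alpha$-Frostman measure on $\R^n$, where
\[
\alpha>\alpha_*(n,k):=\max\Big\{k,\ \frac{n^2+n+k}{2n+1}\Big\}.
\]
Then $(d_{\bm x})_*\mu\in L^2(\R^k)$ for $\mu^k$-almost every $\bm x$.
\end{atheorem}

Note that $\alpha_*(n,k)=k$ if $k>n/2$, and $\alpha_*(n,k)=\frac n2+\frac{n+2k}{4n+2}<\frac{n+1}2$ otherwise.

\begin{atheorem}\label{thm:B}
Let $1\le k\le n/2$ and let $\mu$ be a nondegenerate $\alpha$-Frostman measure on $\R^n$, where
\[
\alpha>\frac n2+\frac{6k}n\log_2\frac nk .
\]
Then $(d_{\bm x})_*\mu$ is absolutely continuous for $\mu^k$-almost every $\bm x$.
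\end{atheorem}

\begin{proof}[Proof of Theorem \ref{thm:simple} from Theorems \ref{thm:A} and \ref{thm:B}]
Take an $\alpha$-Frostman measure $\mu$ on $E$ with $\alpha$ above the threshold. If $\mu$ is nondegenerate, one of the two theorems applies. Otherwise let $H$ be an affine subspace of least dimension $n'<n$ with $\mu(H)>0$. The normalized restriction of $\mu$ to $H$ is nondegenerate in $H$. Moreover $n'\ge\alpha>k$, and $\alpha>\max\{k,\frac{n'+1}2\}\ge\alpha_*(n',k)$. So Theorem \ref{thm:A} applies inside $H$.
\end{proof}

\begin{remark}
The main theorem of \cite{BOP} holds for every Frostman measure, and this is no longer possible at our thresholds. Let $m=\lfloor\frac{n+k-1}2\rfloor$. Put half of the mass on a cube in $\R^m\times\{0\}$ and half on $F\times S^{n-m-1}$, where $F\subset\R^m$ has dimension slightly less than $k$. The Frostman exponent can be arbitrarily close to $m$. Yet for pins in the cube, $d_{\bm x}$ maps the second piece onto a Lipschitz image of $F$, which is null.
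\end{remark}

For Theorem \ref{thm:A} we keep the framework of \cite{BOP}: a reduction to a weighted extension estimate for the paraboloid, followed by the theorem of Du and Zhang \cite{DZ}. In \cite{BOP} the weight is shown to have dimension $\alpha+1$. We show that, after discarding few pins, its dimension is almost $\min\{\alpha+k,n+1\}$. The reason is that the flat spanned by typical pins is thin, which we prove by iterating Ren's radial projection theorem \cite{Ren}. The affine span of the pins is also central in \cite{PSX}. For thin tubes and thin flats in the context of Beck-type theorems, see \cite{OSW,BOZ}.

Theorem \ref{thm:B} takes more work. The spherical waves emitted by two pins interact only near the line through them, so orthogonality is lost only along lines containing many pins. We remove the richest lines at several scales. This goes back to the good/bad decomposition of \cite{GIOW} and its multiscale form in \cite{Liu,GLW}; products of smooth cutoffs like ours appear in the account \cite{ILLLR} of \cite{OAI}. The gain in high dimensions comes from two further observations, which we describe for $k=1$ and frequency $R$.
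\begin{enumerate}
\item At scales where the pins are more spread out than the Frostman condition requires by a factor of about $R^{1/2}$, the pointwise decay of the inner products of the waves already suffices. This decay is exploited in a similar spirit in \cite{HNS}.
\item At the other scales, lines with $N$ pins in $j$ independent directions generate a grid of $N^j$ pins. Kaufman's argument \cite{K} and the thinness of flats then give $N^j\le R^{O(1)}$. We can take $j$ comparable to $n$.
\end{enumerate}
For homogeneous finite sets, an exponent corresponding to $\frac n2+\frac1{2n}$ was obtained by Solymosi and T\'oth \cite{ST}. The only deep results that we use are Theorems \ref{thm:Ren} and \ref{thm:DZ} below. In particular, we do not rely on \cite{OAI}.

\subsection{Applications to distance graphs, cycles and $k$-simplices}
Let $G$ be a graph with vertices $1,\dots,N$, the first $m\ge0$ of which are pairwise non-adjacent and are called pins. Following \cite{BFOPR}, $G$ is \emph{$k$-admissible} if the other vertices can be numbered so that each has at most $k$ neighbors with a smaller number. The passage from stars to such graphs is due to \cite{BFOPR}.

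\begin{corollary}\label{cor:graphs}
Let $E$ be as in Theorem \ref{thm:simple}, and let $G$ be $k$-admissible. There are distinct $x_1,\dots,x_m\in E$ such that the edge-length vectors $(|x_a-x_b|)_{ab\in G}$, with $x_{m+1},\dots,x_N\in E$ distinct, form a set of positive Lebesgue measure.
\end{corollary}

\begin{proof}
The proof of Theorem \ref{thm:simple} gives a non-atomic probability measure $\mu$ on $E$ whose $k$-star measures are almost surely absolutely continuous. By taking marginals, the same holds with fewer than $k$ pins. Sample the vertices independently from $\mu$. For $a>m$ and almost every $x_1,\dots,x_{a-1}$, the lengths of the edges joining $a$ to earlier vertices have an absolutely continuous joint law. By Fubini's theorem and induction on $a$, so does the whole edge-length vector, for almost every choice of the pins.
\end{proof}

Thus pinned $k$-simplices have the threshold of Theorem \ref{thm:simple}. For $2\le k<n$ this is also below the unpinned threshold $\frac{kn^2}{(k+1)n-1}$ given by \cite{GILP,DZ}. Cycles with non-adjacent pins are covered by the case $k=2$.

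\subsection{Notation}
\begin{enumerate}
\item $|v_1\wedge\dots\wedge v_j|$ is the volume of the parallelepiped spanned by $v_1,\dots,v_j$.
\item If $V$ is a Euclidean space, points of the projective space $\PP(V)$ are represented by unit vectors, and the distance between $u$ and $v$ is $|u\wedge v|$.
\item For a subspace $W\subset V$, the map $\pi_W:\PP(V)\setminus\PP(W)\to\PP(W^\perp)$ is induced by orthogonal projection. We write $\pi_W\sigma$ for the image of the part of a measure $\sigma$ lying off $\PP(W)$, and $\pi_u=\pi_{\R u}$.
\item $\beta:\R\to[0,1]$ is smooth and even, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$.
\end{enumerate}

\subsection*{Organization of the paper}
Section \ref{sec:flats} treats thin flats, and Section \ref{sec:A} proves Theorem \ref{thm:A}. Section \ref{sec:reduction} reduces Theorem \ref{thm:B} to an estimate at a single frequency on a sphere. The geometric and analytic halves of that estimate occupy Sections \ref{sec:lines} and \ref{sec:orth}.

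\section{Facts About the Flats Spanned by the Pins}\label{sec:flats}

We use the following special case of \cite[Theorem 1.13]{Ren}. In the notation there, it is the case $\eps=1$ and $A=\emptyset$.

\begin{theorem}[Ren]\label{thm:Ren}
Let $1\le q\le D-1$ be integers and $q-1<t<t'\le q$. Let $\nu_1,\nu_2$ be measures of mass at most $1$ on the unit ball of $\R^D$, with supports at distance $\gtrsim1$ and with $\nu_i(B(x,r))\lesssim r^{t'}$. There is a constant $C$, depending only on $D,t,t'$ and the implicit constants, with the following property. Suppose that $K\ge C$, that $0<r_0\le1$, and that the $r_0$-neighborhood of every affine $q$-plane has $(\nu_1+\nu_2)$-measure less than $1/K$. Then there is a set $B$ with $(\nu_1\times\nu_2)(B)\le C/K$ such that
\[
\nu_2\{y:(x,y)\notin B,\ \dist(y,\ell)\le r\}\le (K/r_0)^Cr^t
\]
for all $x\in\supp\nu_1$, all lines $\ell$ through $x$, and all $r>0$.
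\end{theorem}

In this section we fix $0<s'<s$ with $\lceil s'\rceil=\lceil s\rceil=:q$, an integer $j\ge1$, and exponents $s=s_1>\dots>s_j>s'$. Let $V$ be a Euclidean space of dimension $N\ge q+j$, and let $\sigma$ be a probability measure on $\PP(V)$. Set
\[
\varpi_\sigma(r)=\sup_{H}\sigma\{v:\dist(v,H)\le r\},
\]
where $H$ ranges over linear subspaces of dimension $q+j-1$. For linearly independent $v_1,\dots,v_i$ and $W=\spn(v_1,\dots,v_{i-1})$, set
\[
\Xi_i(v_1,\dots,v_i)=\sup_{r>0}r^{-s_i}(\pi_W\sigma)\big(B(\pi_Wv_i,r)\big).
\]
For dependent tuples put $\Xi_i=\infty$.

\begin{definition}
$\mc G_\sigma(K)$ is the set of $\bm v\in\PP(V)^j$ such that $|v_1\wedge\dots\wedge v_j|\ge1/K$ and $\Xi_j\le K$ for every ordering of $v_1,\dots,v_j$.
\end{definition}

The flats spanned by these tuples rarely pass near a given point.

\begin{lemma}\label{lem:incidence}
For $K\ge1$, every unit vector $u$ and every $r>0$,
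\[
\sigma^j\{\bm v\in\mc G_\sigma(K):\dist(u,\spn\bm v)\le r\}\lesssim K^{1+s}r^{s'} .
\]
\end{lemma}

\begin{proof}
We may assume that $Kr$ is small. For such a tuple, $|u-\sum t_iv_i|\le r$ with some $|t_i|\ge\frac1{2j}$, and by symmetry we may take $i=j$. Fix $v_1,\dots,v_{j-1}$, with span $W$. Since $\dist(v_j,W)\ge1/K$, we have $u\notin W$, and $\pi_Wv_j$ is within $O(Kr)$ of $\pi_Wu$. So all the admissible $v_j$ project into a ball of radius $O(Kr)$ centered at the projection of one of them. Their measure is $\lesssim K(Kr)^{s_j}$.
\end{proof}

The next lemma adds one point at a time.

\begin{lemma}\label{lem:step}
There is $C=C(N,s_1,\dots,s_j)$ such that, if $1\le i<j$, $K\ge C$, $0<r_0\le1$ and $\varpi_\sigma(r_0)\le K^{-C}$, then
\[
\sigma^{i+1}\{\Xi_{i+1}>(K/r_0)^C\}\le2\sigma^i\{\Xi_i>K\}+1/K .
\]
\end{lemma}

\begin{proof}
Fix independent $v_1,\dots,v_{i-1}$, with span $W$. The measure $\sigma_W=\pi_W\sigma$ lives on a projective space of dimension $N-i\ge q+1$. Let $\sigma'$ be its restriction to the set of $u$ such that $\sigma_W(B(u,r))\le Kr^{s_i}$ for all $r$. Every $r$-ball has $\sigma'$-measure $\lesssim Kr^{s_i}$. If $u=\pi_Wv_i$, then $\pi_{W+\R v_i}=\pi_u\circ\pi_W$. It therefore suffices to show that
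\begin{equation}\label{eq:stepgoal}
(\pi_u\sigma_W)(B(\pi_uu',r))\le(K/r_0)^Cr^{s_{i+1}}\quad\text{for all }r>0
\end{equation}
for all $(u,u')$ outside a set of $\sigma'\times\sigma'$-measure $O(K^{-2})$.

Let $\rho=K^{-3/s_i}$. Pairs at distance at most $\rho$ have measure $O(K^{-2})$. Partition the projective space into $K^{O(1)}$ Borel pieces of diameter at most $\rho/100$. Given pieces $U,U'$ at distance at least $\rho/2$, take the affine chart centered midway between them, and rescale it so that they lie in the unit ball at distance $\sim1$. The images of $K^{-1}\sigma'|_U$ and $K^{-1}\sigma'|_{U'}$ give mass $O(r^{s_i})$ to $r$-balls. For a small constant $c$, the $cr_0$-neighborhood of a $q$-plane in the unit ball pulls back into the $r_0$-neighborhood of a subspace of $V$ of dimension $q+i\le q+j-1$. So its mass is at most $\varpi_\sigma(r_0)$.

Fix $t\in(s_{i+1},s_i)$. Apply Theorem \ref{thm:Ren} to each such pair of pieces, with $cr_0$ in place of $r_0$ and a large fixed power of $K$ in place of $K$. This is allowed if $C$ is large. Summing over the pairs, we get a set $B$ with $(\sigma'\times\sigma')(B)\lesssim K^{-2}$ such that each measure
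\[
\sigma'_u=\pi_u\big(\sigma'|_{\{u':(u,u')\notin B\}}\big)
\]
gives mass at most $K_1r^t$ to $r$-balls, where $K_1=(K/r_0)^{O(1)}$.

For each $r$, the set of $z$ with $(\pi_u\sigma_W)(B(z,r))>K^2K_1r^{s_{i+1}}$ is covered by at most $(K^2K_1r^{s_{i+1}})^{-1}$ balls of radius $2r$. Hence its $\sigma_u'$-measure is $\lesssim K^{-2}r^{t-s_{i+1}}$. Summing over dyadic $r\le1$ and integrating in $u$ gives \eqref{eq:stepgoal}.
\end{proof}

\begin{proposition}\label{prop:thin}
\leavevmode
\begin{enumerate}
\item[(a)] If $\sigma(B(v,r))\lesssim r^s$ and $\varpi_\sigma(r)\to0$ as $r\to0$, then $\sigma^j(\mc G_\sigma(K))\to1$ as $K\to\infty$.
\item[(b)] Let $R_m\to\infty$, and let $\sigma_m$ be probability measures with $\sigma_m(B(v,r))\le R_m^{o(1)}r^s$ uniformly in $v,r$. Suppose that for each $t>0$ there is $\gamma>0$ with $\varpi_{\sigma_m}(R_m^{-t})\le R_m^{-\gamma}$ for large $m$. Then for each $\eps>0$ there is $\eta>0$ with $\sigma_m^j(\mc G_{\sigma_m}(R_m^\eps))\ge1-R_m^{-\eta}$ for large $m$.
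\end{enumerate}
\end{proposition}

\begin{proof}
In both cases the volume condition is handled by
\[
\sigma^j\{|v_1\wedge\dots\wedge v_j|<r^j\}\le j\varpi_\sigma(r),\qquad 0<r<1.
\]
In (a), $\Xi_1$ is bounded, and Lemma \ref{lem:step} shows inductively that each $\Xi_i$ is finite almost surely.

In (b), we show by induction on $i$ that, for every $\eps>0$, the event $\Xi_i>R_m^\eps$ has probability at most a fixed negative power of $R_m$ for large $m$. For $i=1$ the event is eventually empty. To pass to $i+1$, take $t=\eps/2C$ and the corresponding $\gamma$. Then apply Lemma \ref{lem:step} with $r_0=R_m^{-t}$ and $K=R_m^{\min\{t,\gamma/C\}}$.
\end{proof}

\section{Weighted Fourier Extension Estimates}\label{sec:A}

In this section we prove Theorem \ref{thm:A}. Write
\[
\mc Ef(z,t)=\int e^{2\pi i(z\cdot y+t|y|^2)}f(y)\,dy,\qquad (z,t)\in\R^n\times\R,
\]
and similarly for measures.

\begin{theorem}[Du--Zhang \cite{DZ}]\label{thm:DZ}
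Let $0<\gamma\le n+1$ and $R\ge1$. Let $w$ be a measure on $B(0,R)\subset\R^{n+1}$ with $w(B(\zeta,r))\lesssim r^\gamma$ for all $\zeta,r$. If $f$ is supported in the unit ball of $\R^n$, then for every $\eps>0$
\[
\int|\mc Ef|^2\,dw\lesssim_\eps R^{\frac{\gamma}{n+1}+\eps}\|f\|_2^2 .
\]
\end{theorem}

Let $\mu$ be a nondegenerate $\alpha$-Frostman measure. After scaling, it is supported in $B(0,1/2)$. Put $\hat x=(-2x,1)\in\R^{n+1}$, and let $\sigma$ be the image of $\mu$ under $x\mapsto\R\hat x$. We use Section \ref{sec:flats} with
\[
N=n+1,\qquad j=k,\qquad s=\min\{\alpha,n-k+1\},
\]
and with $s'$ close to $s$. Proper subspaces are $\sigma$-null, so $\varpi_\sigma(r)\to0$ by compactness of the Grassmannian. Regard $\mc G_\sigma(K)$ as a set $\mc G(K)$ of tuples of pins. Proposition \ref{prop:thin}(a) gives
\begin{equation}\label{eq:exhaust}
\mu^k(\mc G(K))\to1\qquad(K\to\infty).
\end{equation}

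\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $K$; constants may depend on it. Let $\mathfrak m_{\bm x}$ be the image of $\mu$ under $y\mapsto(|y-x_i|^2)_{i\le k}$. Then $|\widehat{\mathfrak m_{\bm x}}(\xi)|=|\mc E\mu(\sum_i\xi_i\hat x_i)|$. As in \cite{BOP}, it follows that
\begin{equation}\label{eq:identity}
\int_{\mc G(K)}\int_{\R^k}|\widehat{\mathfrak m_{\bm x}}(\xi)|^2\,d\xi\,d\mu^k(\bm x)=\int|\mc E\mu|^2\,dw,
\end{equation}
where $w$ is the image of $\mu^k|_{\mc G(K)}\times d\xi$ under $(\bm x,\xi)\mapsto\sum_i\xi_i\hat x_i$.

On $\mc G(K)$ we have $|\sum\xi_i\hat x_i|\sim|\xi|$. So for fixed $\bm x$, the $\xi$ that are mapped into $B(\zeta,r)$ have measure $O(r^k)$, and there are none unless $\spn(\hat x_1,\dots,\hat x_k)$ meets that ball. Hence $w(B(0,R))\lesssim R^k$, and Lemma \ref{lem:incidence} gives
\[
w(B(\zeta,r))\lesssim r^k(r/|\zeta|)^{s'} .
\]
Let $w_R$ be the restriction of $w$ to $\{R/2\le|\zeta|\le R\}$. Then $R^{s'}w_R$ satisfies the hypothesis of Theorem \ref{thm:DZ} with $\gamma=s'+k$.

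Define $\mu_R$ by $\widehat{\mu_R}(\eta)=\beta(|\eta|/10R)\widehat\mu(\eta)$, and put $f_R(y)=\beta(2|y|)\mu_R(y)$. The Frostman condition gives $\|f_R\|_2^2\lesssim R^{n-\alpha}$. If $|(z,t)|\le R$ and $|\eta|\ge10R$, integration by parts shows that the Fourier transform of $\beta(2|y|)e^{2\pi i(z\cdot y+t|y|^2)}$ at $\eta$ is $O_m(|\eta|^{-m})$ for all $m$. So $\mc E\mu-\mc Ef_R=O_m(R^{-m})$ on $B(0,R)$. Therefore
\begin{equation}\label{eq:dyadicA}
\int|\mc E\mu|^2\,dw_R\lesssim R^{-s'+\frac{s'+k}{n+1}+n-\alpha+\eps}.
\end{equation}
As $s'\to s$ and $\eps\to0$, the exponent tends to $k-\alpha$ if $s=n-k+1$. It tends to $\frac{n^2+n+k-(2n+1)\alpha}{n+1}$ if $s=\alpha$. Both limits are negative.

Summing over dyadic $R$ shows that \eqref{eq:identity} is finite. By \eqref{eq:exhaust}, $\mathfrak m_{\bm x}\in L^2$ for almost every $\bm x$. The map $(t_i)\mapsto(t_i^2)$ has bounded Jacobian on bounded sets, so $(d_{\bm x})_*\mu\in L^2$ as well.
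\end{proof}

\begin{remark}
Inserting the factor $(1+|\xi|)^{k+\eps}$ in \eqref{eq:identity} multiplies \eqref{eq:dyadicA} by $R^{k+\eps}$. So if $\alpha>\max\{2k,\frac{n^2+n+kn+2k}{2n+1}\}$, then almost every $\mathfrak m_{\bm x}$ has a continuous density, and the $k$-star set has nonempty interior. For $2\le k<n/2$ this improves the threshold $\frac{n^2+2kn+2k}{2n+1}$ of \cite{BOP}.
\end{remark}

\section{Reduction to an Estimate on the Sphere}\label{sec:reduction}

Freezing all the pins but one turns the $k$-star problem into a problem with one pin on a sphere. Here is the estimate that we need there.

Fix $0<s\le\alpha$ and positive integers $d,j,p,T$ such that
\[
\kappa:=\alpha-\frac{d-1}2>0,\qquad p\ge2\kappa,\qquad \lceil s\rceil+j+p\le d,
\]
and put
\begin{equation}\label{eq:L}
L=\frac{T\kappa+\alpha-s}{j}+2^{-T}+\frac{2\kappa}p .
\end{equation}
Let $c_0>0$, and let $c>0$ be sufficiently small in terms of $d$ and $c_0$. Let $X,Y\subset S^d$ be closed caps of radius $c$ whose centers $x^*,y^*$ satisfy $|x^*\wedge y^*|\ge c_0$. Let $\nu$ and $\mu_0$ be measures of mass at most $1$, on $X$ and $Y$ respectively, such that
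\[
\nu(B(x,r))\le C_0r^\alpha,\qquad\mu_0(B(y,r))\le C_0r^{s+1}.
\]

\begin{proposition}\label{prop:sphere}
For every $\eps>0$ there is $\eta>0$ such that the following holds for all large $R$. There are at most $R^\eps$ disjoint compact sets $S\subset Y$, and Borel functions $M_S:X\times S^d\to[0,1]$, smooth in the second variable, such that:
\begin{enumerate}
\item[(i)] $\iint\big(1-\sum_S1_S(y)M_S(x,y)\big)\,d\nu(x)\,d\mu_0(y)\le R^{-\eta}$;
\item[(ii)] $|\nabla_y^mM_S|\lesssim_mR^{m/2}$ for all $m$;
\item[(iii)] for every measurable family $F_x\in L^2(\R)$ with Fourier supports in $\{|r|\sim R\}$,
\[
\int_{S^d}\Big|\int F_x(x\cdot y)M_S(x,y)\,d\nu(x)\Big|^2dy\lesssim R^{L-\alpha+\eps}\int\|F_x\|_2^2\,d\nu(x).
\]
\end{enumerate}
The constants, including $\eta$ and the lower bound on $R$, are uniform in $X,Y,\nu,\mu_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B} from Proposition \ref{prop:sphere}]
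\emph{Choice of parameters.} If $\alpha>\frac{n+1}2$, Theorem \ref{thm:A} applies. Let $\rho=n/k$. Since $12\log_2\rho\ge\rho$ on $[2,64]$, we may assume that $\alpha\le\frac{n+1}2$ and $\rho>64$. We prove the conclusion for $k'=\max\{k,2\}$ pins; the case $k=1$ then follows by taking a marginal. Choose $\alpha'<\alpha$ close to $\alpha$ and still above the threshold. We use Proposition \ref{prop:sphere} with $\alpha'$ in place of $\alpha$ and with
\[
d=n-k'+1,\qquad s=\alpha'-k',\qquad j=p=\lfloor n/4\rfloor\ge\frac n{4.2},\qquad T=\lceil\log_2\rho\rceil .
\]
Then $0<2\kappa\le k'+1\le3k\le p$. Also $\lceil s\rceil+j+p\le d$, because $\lceil\alpha'\rceil\le\frac n2+1$. Finally,
\[
L\le\frac{4.2(1.5T+5)+1}{\rho}\le\frac{6.3\log_2\rho+28.3}\rho<\frac{12\log_2\rho}{\rho}<2\alpha'-n .
\]
From now on we write $k$ for $k'$.

\emph{Localization.} Let $\mc G(K)$ be as in Section \ref{sec:A}, with the exponent $s'$ there equal to $\alpha'$. Almost every $(x_1,\dots,x_k,y)$ is affinely independent. Fix $K$ and small balls $B_1,\dots,B_k,B$ around affinely independent points. By \eqref{eq:exhaust} and a countable covering, it suffices to show that the image $\mathfrak m_{\bm x}$ of $\mu|_B$ under
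\[
\Phi_{\bm x}(y)=(|y-x_i|^2)_{i\le k}
\]
is absolutely continuous for almost every $\bm x\in\mc G:=\mc G(K)\cap\prod B_i$.

For dyadic $R\ge1$, change one factor at a time to write $\prod_i\beta(\xi_i/2R)-\prod_i\beta(\xi_i/R)$ as a sum of $k$ multipliers. The $i$th is supported where $|\xi_i|\sim R$ and $|\xi|\lesssim R$, and its kernel is bounded in $L^1$. Call the corresponding operator $P_{R,i}$. We shall prove that for some $\eta>0$
\begin{equation}\label{eq:L1}
\int_{\mc G}\|P_{R,i}\mathfrak m_{\bm x}\|_1\,d\mu^k(\bm x)\lesssim R^{-\eta}.
\end{equation}
Summing over $R$ and $i$ then shows that $\mathfrak m_{\bm x}\in L^1$ for almost every $\bm x\in\mc G$.

By symmetry take $i=k$. Fix $x_1,\dots,x_{k-1}$, write $x=x_k$, and let $\mu'$ be the restriction of $\mu$ to $\{x:\bm x\in\mc G\}$. Outside a fixed ball, $P_{R,k}\mathfrak m_{\bm x}$ has $L^1$ norm $O(1/R)$. By duality it is enough to bound, uniformly in the frozen pins,
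\[
I=\int\!\!\int_BG_x(\Phi_{\bm x}(y))\,d\mu(y)\,d\mu'(x),
\]
where $G_x=P_{R,k}g_x$ and the functions $|g_x|\le1$ are supported in that ball. Note that $\|G_x\|_2\lesssim1$ and $\|\nabla^mG_x\|_\infty\lesssim_mR^m$ for $m\ge0$.

\emph{Passing to the sphere.} Put the origin at $x_1$ and let $A=\spn(x_2,\dots,x_{k-1})$, so that $\dim A^\perp=d+1$. Write $y=y'+\varrho_y\bar y$ with $y'\in A$, $\varrho_y>0$ and $\bar y\in S^d\subset A^\perp$, and do the same for $x$. If the balls are small enough, then $\varrho_x,\varrho_y\sim1$ for $x\in B_k$ and $y\in2B$, and $\bar x,\bar y$ range over caps $X,Y$ as above.

Let $\nu$ and $\mu_0$ be the images of $\mu'$ and $\mu|_B$ on $S^d$. The preimage in $B$ of an $r$-cap is covered by $O(r^{-(k-1)})$ balls of radius $r$, so $\mu_0(B(\bar y,r))\lesssim r^{s+1}$. Up to a linear isomorphism of bounded distortion, $x\mapsto\R\bar x$ is the map $x\mapsto\pi_W\hat x$ with $W=\spn(\hat x_1,\dots,\hat x_{k-1})$. So the condition $\Xi_k\le K$ gives $\nu(B(\bar x,r))\lesssim r^{\alpha'}$. Thus Proposition \ref{prop:sphere} applies, and by (i),
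\[
|I|\lesssim R^{-\eta}+\sum_S\int_B|W_S|\,d\mu,\qquad W_S(y)=\int G_x(\Phi_{\bm x}(y))M_S(\bar x,\bar y)\,d\mu'(x).
\]

Let $u=(y',\varrho_y)$, with $y\in2B$. The first $k-1$ coordinates of $\Phi_{\bm x}(y)$ are an injective function of $u$ with Jacobian $\sim1$. The last coordinate is
\[
|y'-x'|^2+\varrho_y^2+\varrho_x^2-2\varrho_x\varrho_y\,\bar x\cdot\bar y .
\]
Hence $G_x(\Phi_{\bm x}(y))=F_{x,u}(\bar x\cdot\bar y)$, where $F_{x,u}$ has frequencies $\sim R$ and $\int\|F_{x,u}\|_2^2\,du\lesssim1$. For each $u$, apply (iii) to the conditional average of $F_{x,u}$ given $\bar x$, and then integrate in $u$. This gives
\[
\|W_S\|^2_{L^2(2B)}\lesssim R^{L-\alpha'+\eps}.
\]

Let $\chi$ be a smooth cutoff supported in $2B$ and equal to $1$ on $B$. By (ii), $|\nabla^m(\chi W_S)|\lesssim_mR^m$. So up to a uniform error $O(1/R)$, the function $\chi W_S$ equals its convolution with a Schwartz approximate identity at scale $R^{-1-\eps}$. The Cauchy--Schwarz inequality and the Frostman condition now give
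\[
\int_B|W_S|^2\,d\mu\lesssim R^{(1+\eps)(n-\alpha')}R^{L-\alpha'+\eps}+R^{-2}.
\]
There are at most $R^\eps$ sets $S$, and $n+L<2\alpha'$. So \eqref{eq:L1} follows if $\eps$ is small.
\end{proof}

\section{Facts About Rich Lines}\label{sec:lines}

The last two sections prove Proposition \ref{prop:sphere}. Fix a small $\eps>0$. We will obtain (iii) with $R^{C\eps}$ in place of $R^\eps$, which is enough, because constants $C$ in exponents depend only on $d$ and $T$. Implicit constants may depend on all the fixed parameters, except that those in $O(c)$ depend only on $d$ and $c_0$. We use Section \ref{sec:flats} with $N=d$, the given $s$ and $j$, and some $s'>s-\eps$.

\subsection{Removing concentration near subspaces}
The measure $\mu_0$ may concentrate near subspaces. We cut it into pieces that no longer do so after a linear change of variables.

For a nonempty compact $S\subset Y$, let $\mc J(S)\subset\R^{d+1}$ be the origin-centered ellipsoid of least volume containing $S\cup B(0,1/R)$. By John's theorem, $\mc J(S)$ lies in $\sqrt{d+1}$ times the symmetric convex hull of that set. So its longest semi-axis is $\sim1$, and the others are $O(c)$. Define
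\[
\theta=\max\big\{R^{-1/2+\eps},\ \text{the $(p+1)$st smallest semi-axis of }\mc J(S)\big\}.
\]
Let $\mc K$ be obtained from $\mc J(S)$ by raising every semi-axis shorter than $\theta$ to $\theta$, and let $|\cdot|_{\mc K}$ be the norm with unit ball $\mc K$. For $x\in X$, the quotient norm
\[
|z|_x=\inf_{t\in\R}|z-tx|_{\mc K}
\]
makes $V_x=\R^{d+1}/\R x$ a Euclidean space. We have $\dist(z,\R x)\lesssim|z|_x$, and so $1\lesssim|y|_x\le1$ for $y\in S$. Let $\mu_S$ be the normalized restriction of $\mu_0$ to $S$, and let $\sigma_x$ be its image in $\PP(V_x)$.

\begin{definition}
The set $S$ is \emph{$\eta$-good} if $\mu_0(S)\ge R^{-\eps}$ and either $\theta=R^{-1/2+\eps}$, or
\[
\sigma_x^j(\mc G_{\sigma_x}(R^\eps))\ge1-R^{-\eta}\quad\text{for every }x\in X.
\]
\end{definition}

\begin{lemma}\label{lem:good}
There is $\eta>0$ such that, for large $R$, every Borel subset of $Y$ of $\mu_0$-measure at least $R^{-\eta}$ contains an $\eta$-good set. This holds uniformly in $X,Y,\mu_0$.
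\end{lemma}

\begin{proof}
Suppose not. Then for each $m\ge2$ there are $R_m\ge m$, caps, a measure $\mu_{0,m}$, and a set $Y_m$ of measure at least $R_m^{-1/m}$ containing no $\frac1m$-good set. For $\gamma>1/m$ let
\[
f_m(\gamma)=\sup\big\{-\log_{R_m}|\mc J(S)|:\ S\subset Y_m\text{ compact},\ \mu_{0,m}(S)\ge R_m^{-\gamma}\big\}.
\]
These functions are nondecreasing and uniformly bounded. Pass to a subsequence along which $f_m(\gamma)\to f(\gamma)$ for every rational $\gamma>0$, and let $f_0=\inf f$. A diagonal argument gives compact sets $S_m\subset Y_m$ with
\[
\mu_{0,m}(S_m)\ge R_m^{-o(1)},\qquad|\mc J(S_m)|\le R_m^{-f_0+o(1)} .
\]
The set $S_m$ is not $\frac1m$-good. So for large $m$ it has $\theta>R_m^{-1/2+\eps}$, and there is a point $x_m$ such that $\sigma_m=\sigma_{x_m}$ satisfies
\[
\sigma_m^j(\mc G_{\sigma_m}(R_m^\eps))<1-R_m^{-1/m}.
\]
We obtain a contradiction by checking the hypotheses of Proposition \ref{prop:thin}(b).

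The preimage in $S_m$ of an $r$-ball of $\PP(V_{x_m})$ lies within $O(r)$ of a great circle. It is covered by $O(1/r)$ balls of radius $r$, so $\sigma_m(B(v,r))\le R_m^{o(1)}r^s$.

Next let $0<t<1/2$, and let $H\subset V_{x_m}$ have dimension $\lceil s\rceil+j-1\le d-p-1$. Its annihilator in $x_m^\perp$ has dimension at least $p+1$. Hence it contains a unit vector $\xi$ in the span of the $d+1-p$ longest axes of $\mc J(S_m)$. These axes were not altered, so
\[
h:=\max_{z\in\mc K}\xi\cdot z=\max_{z\in\mc J(S_m)}\xi\cdot z\ge\theta .
\]
Every $y\in S_m$ whose image is within $R_m^{-t}$ of $H$ belongs to
\[
S'=\{y\in S_m:|\xi\cdot y|\le R_m^{-t}h\}.
\]
The slab $\{|\xi\cdot z|\le R_m^{-t}h\}$ contains $B(0,1/R_m)$, and its intersection with $\mc J(S_m)$ lies in a centered ellipsoid of volume $O(R_m^{-t}|\mc J(S_m)|)$. So $|\mc J(S')|\le R_m^{-f_0-t+o(1)}$ if $S'$ is nonempty. Choose a rational $\gamma>0$ with $f(\gamma)<f_0+t$. Then $\mu_{0,m}(S')<R_m^{-\gamma}$ for large $m$, uniformly in $H$. Thus $\varpi_{\sigma_m}(R_m^{-t})\le R_m^{-\gamma+o(1)}$, as required.
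\end{proof}

Applying the lemma repeatedly, we find at most $R^\eps$ disjoint $\eta$-good sets that cover $Y$ up to $\mu_0$-measure $R^{-\eta}$. These are the sets $S$ of Proposition \ref{prop:sphere}. From now on we fix one of them.

\subsection{Cells and their coordinates}
Put $\|z\|_x=|z|+|z|_x$. Write $z=tx+z'$ with $|z'|_{\mc K}=|z|_x$. Then $|t|\lesssim\|z\|_x$, and hence
\begin{equation}\label{eq:slow}
\|z\|_{x'}\lesssim(1+|x|_{x'})\|z\|_x\qquad(x,x'\in X).
\end{equation}
Let $\mathfrak d(x,x')=\max\{|x|_{x'},|x'|_x\}$. Choose a maximal set of points of $X$ with $\mathfrak d>1$ for distinct pairs. It is finite, since $\mathfrak d(x,x')\le|x-x'|/\theta$. Partition $X$ into Borel \emph{cells} $\Gamma$, each with one of these points as its center $x_\Gamma$, so that $\mathfrak d(x,x_\Gamma)\le1$ on $\Gamma$. Then
\begin{equation}\label{eq:neighbors}
\text{for each $\Gamma$, only $O(1)$ cells $\Gamma'$ have $\mathfrak d(x_\Gamma,x_{\Gamma'})\lesssim1$.}
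\end{equation}
Indeed, by \eqref{eq:slow} their centers form a bounded and $\gtrsim1$-separated set for the norm $\|\cdot\|_{x_\Gamma}$.

Fix a cell $\Gamma$ and put $e_0=x_\Gamma$. Let $e_1,\dots,e_d$ be orthonormal axes of the projection of $\mc K$ to $e_0^\perp$, with semi-axes $\theta_1\le\dots\le\theta_d$. The ellipsoid $\mc K$ has at least $p+1$ semi-axes equal to $\theta$ and none shorter, so
\[
\theta_1=\dots=\theta_p=\theta,\qquad\theta_{d-1}=O(c),\qquad\theta_d\sim1 .
\]
For $y\in\R^{d+1}$ we use the linear coordinates $y_i=y\cdot e_i$. For pins $x\in X$ we use the projective coordinates $x_i=(x\cdot e_i)/(x\cdot e_0)$, $1\le i\le d$, which are $O(c)$. Define vectors in $\R^d$ by
\[
\tilde x=(x_i/\theta_i)_{i=1}^d,\qquad\tilde y=(y_i/\theta_i)_{i=1}^d,\qquad v(x,y)=\tilde y-y_0\tilde x .
\]
Thus $v(x,y)$ is the direction, in the rescaled chart, of the line through $x$ and $y$.

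Let $\chi_Y$ be a smooth cutoff equal to $1$ on $Y$ and supported in the doubled cap $2Y$. Put $\chi_\Gamma(y)=\beta(|\tilde y|)\chi_Y(y)$. Then $\chi_\Gamma=1$ on $S$. On $2Y$ we have $y_i=O(c)$ for $1\le i<d$, and therefore $|y_d|\ge c_0/2$. It follows that
\[
|\tilde x|\le2,\qquad|v(x,y)|\sim|v_d(x,y)|\sim1\qquad(x\in\Gamma,\ y\in\supp\chi_\Gamma).
\]
For $x\in\Gamma$, \eqref{eq:slow} gives $\|z\|_x\sim|z_0|+|\tilde z|$. Passing to the quotient by $\R x$, we see that
\begin{equation}\label{eq:ident}
z\mapsto v(x,z)\text{ identifies $V_x$ with $\R^d$ with bounded distortion.}
\end{equation}

\subsection{Counting points on lines}

\begin{lemma}\label{lem:rich}
Suppose that $\theta>R^{-1/2+\eps}$. Let $A\ge1$ be a constant and $1/R\le\delta\le1$. Let $\mc P\subset\Gamma$ be a finite set whose points $\tilde x$ lie in distinct dyadic $\delta$-cubes, with at most $\Lambda(r/\delta)^s$ of them in any ball of radius $r\ge\delta$. Put
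\[
\mathfrak n(x,y)=\#\{x'\in\mc P:|(\tilde x'-\tilde x)\wedge v(x,y)|\le3A\delta\}.
\]
Then, with $\eta'=\min\{\eps,\eta/2j\}$,
\[
\sum_{x\in\mc P}\mu_S\{y:\mathfrak n(x,y)>R^{C\eps}\Lambda^{1/j}\}\lesssim R^{-\eta'}\#\mc P .
\]
\end{lemma}

\begin{proof}
For $y\in S$, the quantity $|(\tilde x'-\tilde x)\wedge v(x,y)|$ is comparable to the distance between the images of $(1,\tilde x)$ and $(1,\tilde x')$ under $\pi_{(y_0,\tilde y)}$. Cut the target of this projection into pieces of diameter at most $\delta$, measurably in $y$, so that each $\delta$-ball meets $O(1)$ pieces. This partitions $\mc P$ into \emph{$y$-tubes}. Let $N=R^{C_1\eps}\Lambda^{1/j}$, with $C_1$ large. Call a tube \emph{rich} if it has at least $N$ points, and let $\mc P_y$ be the union of the rich $y$-tubes.

If $\mathfrak n(x,y)>R^\eps N$, then one of the $O(1)$ tubes near the tube of $x$ is rich. The tube of $x$ is either rich itself or has fewer points than that one. So the number of such $x$ is $O(\#\mc P_y)$. It therefore suffices to prove that $\int\#\mc P_y\,d\mu_S(y)\le\gamma\#\mc P$, where $\gamma=R^{-\eta'}$. Suppose that this fails.

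Choose $\bm y=(y^1,\dots,y^j)$ at random according to $\mu_S^j$. Say that $\bm y$ is \emph{thin for $x$} if its image in $\PP(V_x)^j$ lies in $\mc G_{\sigma_x}(R^\eps)$. Start from the set of $x\in\bigcap_i\mc P_{y^i}$ for which $\bm y$ is thin. By H\"older's inequality and the goodness of $S$, its expected size is at least $(\gamma^j-R^{-\eta})\#\mc P\ge\frac12\gamma^j\#\mc P$.

Now prune this set. Whenever a rich $y^i$-tube contains some, but fewer than $\gamma^jN/4j$, of the remaining points, delete them. There are at most $j\#\mc P/N$ rich tubes, so the expected number of survivors is at least $\frac14\gamma^j\#\mc P$. Each survivor $x$ begins at least $(\gamma^jN/4j)^j$ chains $x=x^0,x^1,\dots,x^j$ of survivors in which $x^{i-1}$ and $x^i$ share a $y^i$-tube.

For such a chain, $\tilde x^i=\tilde x^{i-1}+t_iv(x^{i-1},y^i)+O(\delta)$, where $t_i$ is chosen to make the last coordinates agree exactly. In particular $t_i=O(c)$, so $|t_i|\le1/2$. With $z^i=\tilde x^i-\tilde x$ and $v^i=v(x,y^i)$, this reads
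\[
z^i=(1-t_iy^i_0)z^{i-1}+t_iv^i+O(\delta).
\]
By induction, $z^i$ is within $O(\delta)$ of $\spn(v^1,\dots,v^i)$. By thinness and \eqref{eq:ident}, $v^i$ is at distance $\gtrsim R^{-\eps}$ from $\spn(v^1,\dots,v^{i-1})$. So $z^i$ determines $t_i$, and then $z^{i-1}$, up to $O(R^\eps\delta)$. Hence at most $O(R^{dj\eps})$ chains from $x$ share an endpoint.

Consider the pairs $(x,x')\in\mc P^2$ such that $\bm y$ is thin for $x$ and $\tilde x'-\tilde x$ is within $O(\delta)$ of $\spn(v^1,\dots,v^j)$. We have shown that their expected number is
\[
\gtrsim R^{-dj\eps}\gamma^{j+j^2}N^j\,\#\mc P .
\]
On the other hand, by Lemma \ref{lem:incidence} and \eqref{eq:ident} it is
\[
\lesssim R^{(1+s)\eps}\sum_{x,x'\in\mc P}\Big(\frac{\delta}{\delta+|\tilde x-\tilde x'|}\Big)^{s-\eps}\lesssim R^{(2+s)\eps}\Lambda\,\#\mc P .
\]
Since $\gamma\ge R^{-\eps}$, these bounds are incompatible if $C_1$ is large in terms of $d$.
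\end{proof}

\section{Orthogonality Estimates}\label{sec:orth}

\subsection{The interaction of two waves}
We keep the coordinates of a cell $\Gamma$. For $x\in\Gamma$, $y\in2Y$ and $1\le i<d$, let
\[
\omega_i(x,y)=\frac{y_i-y_0x_i}{y_d-y_0x_d}.
\]
Then $|\omega_i|\lesssim\theta_i$ on $\supp\chi_\Gamma$. Below, $F_x$ is as in Proposition \ref{prop:sphere}(iii), and $u_x(y)=F_x(x\cdot y)$. An error in a pairing of $u_x$ with $u_{x'}$ is \emph{negligible} if it is $O_m(R^{-m})\|F_x\|_2\|F_{x'}\|_2$ for every $m$. After integration in $x$ and $x'$, such errors are admissible in (iii).

\begin{lemma}\label{lem:zone}
Let $x\in\Gamma$, $x'\in X$, $\Delta_i=x_i'-x_i$ and $\max\{|\Delta_d|,1/R\}\lesssim\tau\lesssim1$. Let $a=\chi_\Gamma b$ or $a=\chi_\Gamma^2b$, where $|\nabla^mb|\lesssim_m(R\tau)^{m/2}$ for all $m\ge0$. Put
\[
w_i=\max\Big\{\Big(\frac\tau R\Big)^{1/2},\frac1{R\theta_i}\Big\},\qquad
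\mc Z=\{y\in\supp\chi_\Gamma:|\Delta_i-\omega_i(x,y)\Delta_d|\le2R^\eps w_i\text{ for all }i<d\}.
\]
Then, up to a negligible error,
\begin{equation}\label{eq:zone}
\Big|\int_{S^d}u_x\overline{u_{x'}}\,a\Big|\le\int_{\mc Z}|u_xu_{x'}a| .
\end{equation}
If in addition $x'\in\Gamma$ and $\tau\sim\max\{|\Delta_d|,1/R\}$, then
\begin{equation}\label{eq:size}
\int_{\mc Z}|u_xu_{x'}|\lesssim R^{d\eps}\prod_{i<d}\min\{\theta_i,(R\tau)^{-1/2}\}\ \|F_x\|_2\|F_{x'}\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The vectors $\xi_i=e_i-x_ie_0$, $1\le i\le d$, are orthogonal to $x$. For $i<d$ consider the rotation field
\[
Z_i(y)=(\xi_d\cdot y)\xi_i-(\xi_i\cdot y)\xi_d .
\]
It is tangent to $S^d$, it is divergence free, and $Z_iu_x=0$. With $\psi_i=\Delta_i-\omega_i\Delta_d$, we have
\[
Z_i(x'\cdot y)=(x'\cdot e_0)(\xi_d\cdot y)\psi_i ,
\]
and the first two factors have size $\sim1$ on $2Y$.

The field $Z_i$ differentiates only in $y_0,y_i,y_d$. So $|Z_i^m\chi_\Gamma|\lesssim_m\theta_i^{-m}$, and hence $|Z_i^ma|\lesssim_m(Rw_i)^m$. All derivatives of $\psi_l$ of positive order are $O(\tau)$, and $\tau/w_l\le(R\tau)^{1/2}\le Rw_i$. Thus the cutoffs $\beta_l=\beta(\psi_l/(R^\eps w_l))$ obey the same bounds as $a$. Write
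\[
1=\prod_{l<d}\beta_l+\sum_{i<d}(1-\beta_i)\prod_{l<i}\beta_l .
\]
The first term gives the right side of \eqref{eq:zone}. On the support of the $i$th term of the sum, $|\psi_i|\ge R^\eps w_i$, and we integrate by parts repeatedly along $Z_i$. Each step replaces $F_{x'}$ by its primitive, which gains $R^{-1}$ in $L^2$, and costs $O((R^\eps w_i)^{-1}Rw_i)$. So each step gains $R^{-\eps}$, which proves \eqref{eq:zone}.

The functions $x\cdot y$ and $\omega_1,\dots,\omega_{d-1}$ are polar coordinates about $x$ on $2Y$, with Jacobian $\sim1$. Under the additional hypotheses, $\mc Z$ confines $\omega_i$ to an interval of length
\[
\lesssim R^\eps\min\{\theta_i,w_i/\tau\}\le R^\eps\min\{\theta_i,(R\tau)^{-1/2}\}.
\]
This bounds $\int_{\mc Z}|u_x|^2$. The expression $(y_d-y_0x_d)\psi_i$ only changes sign when $x$ and $x'$ are exchanged, so the same argument bounds $\int_{\mc Z}|u_{x'}|^2$. Now \eqref{eq:size} follows from the Cauchy--Schwarz inequality.
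\end{proof}

Set $\delta_*=R^{2\eps-1}\theta^{-2}\in[1/R,1]$. If $\tau\ge\delta_*$, then $w_i=(\tau/R)^{1/2}$ and $R^\eps w_i/\theta_i\le(\tau\delta_*)^{1/2}$. Dividing the $i$th inequality in the definition of $\mc Z$ by $\theta_i$, we obtain in this case
\begin{equation}\label{eq:rescaledzone}
|(\tilde x'-\tilde x)\wedge v(x,y)|\lesssim(\tau\delta_*)^{1/2}\qquad(y\in\mc Z).
\end{equation}

\subsection{Construction of the cutoffs}
For $0\le l\le T$, let $\tau_l$ be the least power of $2$ that is at least $\delta_*^{1-2^{-l}}$. Then
\[
1=\tau_0\ge\dots\ge\tau_T\ge\delta_*,\qquad\tau_{l+1}\sim(\tau_l\delta_*)^{1/2}.
\]
An \emph{$r$-cube} will mean the set of $x\in\Gamma$ for which $\tilde x$ lies in a given dyadic cube of side $r$. Its $\nu$-measure is $O(r^\alpha)$. Call it \emph{heavy} if its measure is at least $R^{-\kappa}r^\alpha$, and \emph{light} otherwise.

For $x\in\Gamma$ and $l<T$, let $\delta_l$ be the least $r\in[\tau_{l+1},\tau_l)$ such that the $r$-cube containing $x$ is heavy. If there is none, let $\delta_l=\tau_l$. Sort the points of $\Gamma$ into $O((\log R)^{2T})$ \emph{classes}, according to the values of the $\delta_l$ and, when $\delta_l<\tau_l$, the dyadic size of the measure of the $\delta_l$-cube containing $x$.

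Fix a class $\Omega$, an index $l<T$ and a $\tau_l$-cube $D$. In each $\delta_l$-cube $Q\subset D$ meeting $\Omega$ pick a point $x_Q$, and let $\mc P$ be the set of these points. Define $\mathfrak n$ as in Lemma \ref{lem:rich}, with $\delta=\delta_l$ and a large constant $A$. Put
\[
N_l=R^{C\eps}\big(R^\kappa(\tau_l/\tau_{l+1})^{\alpha-s}\big)^{1/j}.
\]
We claim that
\begin{equation}\label{eq:bad}
\sum_Q\nu(Q)\,\mu_S\{y:\mathfrak n(x_Q,y)>N_l\}\lesssim R^{-\eta'}\nu(D).
\end{equation}
If $\delta_l=\tau_l$, there is at most one cube and the left side vanishes. Otherwise $\delta_*<1$, so $\theta>R^{-1/2+\eps}$. The cubes $Q$ are then heavy and have comparable measures. A ball of radius $r\in[\delta_l,\tau_l]$ contains $O(R^\kappa(r/\delta_l)^\alpha)$ of the points $\tilde x_Q$. So Lemma \ref{lem:rich} applies with $\Lambda\lesssim R^\kappa(\tau_l/\tau_{l+1})^{\alpha-s}$ and gives \eqref{eq:bad}.

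For two of these cubes, let
\[
\beta_{QQ'}(y)=\beta\Big(\frac{|(\tilde x_{Q'}-\tilde x_Q)\wedge v(x_Q,y)|}{A\delta_l}\Big).
\]
This is symmetric in $Q$ and $Q'$. The wedge product is a linear function of $y$ of norm $O(\tau_l/\theta)$, and $\tau_l/(\theta\delta_l)\lesssim(R\tau_l)^{1/2}$. Take the neighborhood of $\{y:\mathfrak n(x_Q,y)\le N_l\}$ whose width is a small multiple of $\theta\delta_l/\tau_l$, and mollify its indicator at half that scale. This gives a function $0\le M_{l,Q}\le1$ such that
\begin{equation}\label{eq:mask}
\begin{gathered}
M_{l,Q}(y)=1\ \text{ if }\mathfrak n(x_Q,y)\le N_l,\qquad \sum_{Q'}\beta_{QQ'}\le N_l\ \text{ on }\supp M_{l,Q},\\
|\nabla^mM_{l,Q}|+|\nabla^m\beta_{QQ'}|\lesssim_m(R\tau_l)^{m/2}.
\end{gathered}
\end{equation}
For $x\in\Omega$, let $Q_l(x)$ be the $\delta_l$-cube containing $x$, and define
\[
M_S(x,y)=\chi_\Gamma(y)\prod_{l<T}M_{l,Q_l(x)}(y).
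\]

Property (ii) follows from \eqref{eq:mask} and $\theta\ge R^{-1/2}$. For (i), sum \eqref{eq:bad} over $D$, $l$, the classes and the cells to get
\[
\iint(1-M_S)\,d\nu\,d\mu_S\lesssim(\log R)^{2T}R^{-\eta'}.
\]
The sets $S$ cover all but $R^{-\eta}$ of $\mu_0$, so (i) holds with a smaller $\eta$.

\subsection{Proof of Proposition \ref{prop:sphere}(iii)}
Fix a class $\Omega\subset\Gamma$. For a Borel set $D\subset\Gamma$ and $0\le l\le T$, write
\[
W_l(D)=\int_{D\cap\Omega}u_x\,\chi_\Gamma\prod_{l\le i<T}M_{i,Q_i(x)}\,d\nu(x),\qquad
\mathfrak e(D)=\int_{D\cap\Omega}\|F_x\|_2^2\,d\nu(x).
\]
Let $g_l$ be the least number $g_l\ge R^{-\alpha}$ such that $\|W_l(D)\|_2^2\le g_l\mathfrak e(D)$ for all $\tau_l$-cubes $D$.

\smallskip
\emph{Step 1: from $\tau_l$ to $\delta_l$.} For a $\tau_l$-cube $D$ we have $W_l(D)=\sum_QM_{l,Q}W_{l+1}(Q)$. Expand the square of the norm, and insert $1=\beta_{QQ'}+(1-\beta_{QQ'})$ in the term indexed by $Q,Q'$. For $x\in Q$ and $x'\in Q'$, apply Lemma \ref{lem:zone} with $\tau=\tau_l$. By \eqref{eq:rescaledzone},
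\[
|(\tilde x_{Q'}-\tilde x_Q)\wedge v(x_Q,y)|\lesssim\tau_{l+1}+\delta_l\lesssim\delta_l\qquad(y\in\mc Z).
\]
So $\beta_{QQ'}=1$ on $\mc Z$ if $A$ is large, and the terms containing $1-\beta_{QQ'}$ are negligible. For the other terms we use $2|ab|\le|a|^2+|b|^2$ and \eqref{eq:mask}. This yields
\begin{equation}\label{eq:step1}
\|W_l(D)\|_2^2\lesssim N_l\sum_Q\|W_{l+1}(Q)\|_2^2+R^{-\alpha}\mathfrak e(D).
\end{equation}

\smallskip
\emph{Step 2: from $\delta_l$ to $\tau_{l+1}$.} Split a $\delta_l$-cube $Q$ into $\tau_{l+1}$-cubes and expand $\|W_{l+1}(Q)\|_2^2$. Pairs of cubes at distance at most $A\tau_{l+1}$ contribute $O(g_{l+1}\mathfrak e(Q))$. For $x,x'$ in any other pair, $r=|\tilde x-\tilde x'|$ satisfies $A\tau_{l+1}\le r\lesssim\delta_l$.

Only cutoffs of index at least $l+1$ are present, so Lemma \ref{lem:zone} applies with $\tau=r$. If $\mc Z\ne\emptyset$, then \eqref{eq:rescaledzone} gives $r\lesssim|\Delta_d|+A^{-1/2}r$, so $|\Delta_d|\sim r$. By \eqref{eq:size}, the pairing of the two waves is therefore
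\[
\lesssim R^{d\eps}(Rr)^{-(d-1)/2}\|F_x\|_2\|F_{x'}\|_2 .
\]
All cubes that meet $\Omega$ and have side in $[\tau_{l+1},\delta_l)$ are light. So the points $x'\in Q\cap\Omega$ with $|\tilde x'-\tilde x|\sim r$ have measure $O(R^{-\kappa}r^\alpha)$. Since
\[
R^{-\kappa}r^\alpha(Rr)^{-(d-1)/2}=R^{-\alpha}r^\kappa,
\]
Schur's test bounds the total contribution of these pairs by $O(R^{d\eps-\alpha}\mathfrak e(Q))$. Together with \eqref{eq:step1}, this gives
\begin{equation}\label{eq:recursion}
g_l\lesssim R^{d\eps}N_l\,g_{l+1}.
\end{equation}

\smallskip
\emph{Step 3: the last scale.} Let $\tau_*=\max\{R^{-1},R^{-1-2\kappa/p}\theta^{-2}\}$. Cut a $\tau_T$-cube into slabs in which $x_d$ ranges over an interval of length $\tau_*$. The number of slabs is
\[
\lesssim1+\tau_T/\tau_*\lesssim R^{2\eps+2^{-T}+2\kappa/p},
\]
and by the Cauchy--Schwarz inequality we lose this factor by treating them separately.

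Within a slab the amplitude is $\chi_\Gamma^2$. Consider the pairs with $\max\{|\Delta_d|,1/R\}\sim\tau$, where $1/R\le\tau\le\tau_*$. The set $\mc Z$ is empty unless
\[
|\Delta_i|\lesssim R^\eps\max\{\tau\theta_i,(R\theta_i)^{-1}\}\quad\text{for all }i<d .
\]
For fixed $x$, cover this box by balls of radius $\tau$ and use \eqref{eq:size}. The contribution of these pairs to Schur's test is
\[
\lesssim R^{2d\eps}\tau^\alpha\prod_{i<d}\Big(\min\{\theta_i,(R\tau)^{-1/2}\}\max\{1,(R\tau\theta_i)^{-1}\}\Big).
\]
Every factor of the product is at most $(R\tau)^{-1/2}$, and the first $p$ factors are at most $\max\{\theta,(R\tau)^{-1}\}$. So the contribution is
\[
\lesssim R^{2d\eps-\alpha}(R\tau)^\kappa\max\{R\tau\theta^2,(R\tau)^{-1}\}^{p/2}\lesssim R^{2d\eps-\alpha},
\]
by the condition $p\ge2\kappa$ and the choice of $\tau_*$. Summing over dyadic $\tau$, we obtain
\begin{equation}\label{eq:last}
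g_T\lesssim R^{C\eps+2^{-T}+2\kappa/p-\alpha}.
\end{equation}

\smallskip
\emph{Step 4: summation.} We have $\prod_{l<T}\tau_l/\tau_{l+1}=1/\tau_T\le R$. So \eqref{eq:recursion}, \eqref{eq:last} and \eqref{eq:L} give
\[
g_0\lesssim R^{L-\alpha+C\eps}.
\]
A cell consists of $O(1)$ unit cubes and $O((\log R)^{2T})$ classes. This proves (iii), with $R^{C\eps}$, when the integral in $x$ is restricted to one cell.

Finally let $x\in\Gamma$ and $x'\in\Gamma'$. Apply Lemma \ref{lem:zone} with $\tau=1$ and $a=M_S(x,\cdot)M_S(x',\cdot)$. Here $R^\eps w_i=R^{\eps-1/2}\le\theta_i$. So the pairing is negligible unless $|x_i'|\lesssim\theta_i$ for all $i$, that is, unless $|x'|_{x_\Gamma}\lesssim1$. By symmetry it is also negligible unless $|x|_{x_{\Gamma'}}\lesssim1$. By \eqref{eq:slow}, these two conditions imply $\mathfrak d(x_\Gamma,x_{\Gamma'})\lesssim1$. In view of \eqref{eq:neighbors}, each cell interacts with only $O(1)$ cells, and (iii) follows. This completes the proof of Proposition \ref{prop:sphere}, and with it the proof of Theorem \ref{thm:B}. \qed

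\begin{thebibliography}{BFOPR}

\bibitem[BFOPR]{BFOPR} T. Borges, B. Foster, Y. Ou, E. Palsson and F. Romero Acosta, \emph{Falconer-type results for any finite graph with multiple pins}, arXiv:2603.01954.

\bibitem[BOP]{BOP} T. Borges, Y. Ou and M. Pasquariello, \emph{From weighted paraboloid restriction to $k$-stars and distance graphs}, arXiv:2607.10574.

\bibitem[BOZ]{BOZ} P. Bright, A. Ortiz and D. Zakharov, \emph{A continuum Beck-type theorem for hyperplanes}, arXiv:2510.10907.

\bibitem[BIY]{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

\bibitem[CS]{CS} M. Cs\"ornyei and D. M. Stull, \emph{Hyperplane incidences and distance sets in higher dimensions}, arXiv:2609.38742.

\bibitem[DORZ]{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.

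\bibitem[DZ]{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. \textbf{189} (2019), 837--861.

\bibitem[F]{F} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem[GLW]{GLW} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.

\bibitem[GILP]{GILP} A. Greenleaf, A. Iosevich, B. Liu and E. Palsson, \emph{A group-theoretic viewpoint on Erd\H os--Falconer problems and the Mattila integral}, Rev. Mat. Iberoam. \textbf{31} (2015), 799--810.

\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem[HNS]{HNS} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. \textbf{206} (2011), 55--92.

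\bibitem[ILLLR]{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem[IPPS]{IPPS} A. Iosevich, M.-Q. Pham, T. Pham and C.-Y. Shen, \emph{Pinned simplices and connections to product of sets on paraboloids}, Indiana Univ. Math. J. \textbf{74} (2025).

\bibitem[K]{K} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem[L]{Liu} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates}, preprint, 2026.

\bibitem[O]{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem[OSW]{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. \textbf{34} (2024), 164--201.

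\bibitem[PSX]{PSX} T. Pham, C.-Y. Shen and B. Xue, \emph{Distribution of simplices in the discrete and continuous settings}, arXiv:2608.01274.

\bibitem[R]{Ren} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.

\bibitem[ST]{ST} J. Solymosi and C. D. T\'oth, \emph{Distinct distances in homogeneous sets in Euclidean space}, Discrete Comput. Geom. \textbf{35} (2006), 537--549.

\end{thebibliography}

\end{document}
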